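\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\demo}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\title{The generation problem for arithmetic groups\\ and the isomorphism problem for extensions of $\Z^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be an arithmetic subgroup of an almost $\Q$-simple group of $\Q$-rank at least two, whose relative root
system is not $B_2$ or $BC_2$. We prove that no algorithm distinguishes the tuples which generate $\Gamma$ from the
tuples which freely generate a free group. This applies to $SL_n(\mathcal O)$ for every $n\geqslant 3$ and every ring of
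integers $\mathcal O$, and to $G_2(\Z)$. In particular, the uniform membership problem for $SL_3(\Z)$ and the coset
intersection problem for $GL_3(\Z)$ are unsolvable. As an application, the isomorphism problem for groups of the form
$\Z^3\rtimes F_m$ is unsolvable, even when one of the two groups is fixed.
\end{abstract}

\section{Introduction}\label{intro}

Let $\Gamma$ be a finitely generated group of matrices. Given finitely many elements of $\Gamma$, one would like to know
whether they generate $\Gamma$, whether they generate a subgroup of finite index, and whether this subgroup contains a
further given element. These are the \emph{generation problem}, the \emph{finite index problem} and the \emph{uniform
membership problem} for $\Gamma$. All three are solvable for $SL_2(\Z)$, which is virtually free. On the other hand,
Mihailova~\cite{Mih} showed that membership is unsolvable in $F_2\times F_2$, and hence in $SL_4(\Z)$, and
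Miller~\cite{Mil} used her construction to treat the generation problem in products of free groups.

The group $SL_3(\Z)$ does not contain $F_2\times F_2$, and its membership problem is a well known open question; see
Problem~(MA3) in~\cite{BMSh} and the survey~\cite{DF}, which also raises the finite index problem. Our starting point is
the paper~\cite{BMV} of Bogopolski, Martino and Ventura. They related the conjugacy problem in $\Z^n\rtimes F_m$ to the
orbits of subgroups of $GL_n(\Z)$, and obtained positive answers for $n=2$ and negative ones for $n\geqslant 4$. Their
Question~8 concerns the missing dimension. It asks, among other things, whether the coset intersection problem for
$GL_3(\Z)$ is solvable.

There has been recent progress nearby. Ye and Zhang~\cite{YeZ} proved that $SL_3(\Z)$ is not Howson.
Kazachkov~\cite{Kaz} proved that membership is unsolvable in the right-angled Artin group of the pentagon, which does not
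contain $F_2\times F_2$ either. Yang and Zhang~\cite{YZ} deduced that freeness is undecidable for integral matrices of a
certain fixed size. Here we settle dimension three and, with it, every arithmetic group whose relative root system
contains $A_2$.

\begin{thm}\label{main}
Let $\mathbf G$ be a connected, almost $\Q$-simple algebraic group of $\Q$-rank at least $2$, whose relative root system
is not $B_2$ or $BC_2$, and let $\Gamma\leqslant\mathbf G(\Q)$ be an arithmetic subgroup. There is no algorithm which
answers ``yes'' on all the tuples generating $\Gamma$, and ``no'' on all the tuples in $\Gamma$ which freely generate a
free group. In particular, the generation problem, the finite index problem and the uniform membership problem for
$\Gamma$ are unsolvable.
\end{thm}

The theorem is deduced from the following more precise statement about the smallest case.

\begin{thm}\label{sl3}
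There exist $m\geqslant 2$, a recursively enumerable and non-recursive set $\mathcal H$ of positive integers, and a
computable sequence $(S_x)_{x\geqslant 1}$ of $m$-tuples in $SL_3(\Z)$, such that $S_x$ generates $SL_3(\Z)$ if
$x\in\mathcal H$, and freely generates a free group if $x\notin\mathcal H$.
\end{thm}

Let us describe the proof. We build a free group $F\leqslant SL_3(\Z)$ which runs a counter machine on vectors. If the
machine halts, then the initial vector $v$ lies on the axis of a transvection of $F$. Next we adjoin the contragredient
copy $F^*$ of $F$, placed by means of a bilinear form for which every plane through $v$ is isotropic. In the halting
case, the transvection and its copy generate a Heisenberg group, and this forces $\langle F,F^*\rangle=SL_3(\Z)$. The
difficulty is to show that $\langle F,F^*\rangle=F*F^*$ in the other case. A limit point of $F^*$ then lies on a limit
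line of $F$, so the usual ping-pong has no room. We show that the relevant pairing is a sum of three main terms, and we
tune the machine so that their sizes are $\mu^{i}$, $\mu^{j+1/3}$ and $\mu^{k+2/3}$, for a large number $\mu$ and
integers $i,j,k$. Thus, they never cancel.

Several ingredients are borrowed. The arithmetic form of counter machines is due to Minsky~\cite{Min} and
Conway~\cite{Con}, and its undirected version is also used in~\cite{Kaz}. Running a machine in both directions, with
some rules locked by an equation, is familiar from the $S$-machines of~\cite{SBR}. Profinitely dense free subgroups go
back to Margulis and Soifer~\cite{MS}. The passage from two transvections to the whole group is due to
Venkataramana~\cite{Ven}, and Gelander and Meiri~\cite{GM} combined it with ping-pong.

Our results concern algorithms which take the subgroup as part of their input. We do not obtain a single subgroup of
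$SL_3(\Z)$ with unsolvable membership problem.

Matrices act on column vectors from the left. Covectors are rows, so $\varphi g$ is the pull-back of $\varphi$ by $g$,
and $c\varphi$ is a matrix of rank one when $c$ is a vector. We write $e_1,e_2,e_3$ for the standard basis of $\R^3$,
$e_1^*,e_2^*,e_3^*$ for its dual, and $|\cdot|$ for the Euclidean norm.

Section~\ref{prelim} collects the preliminaries. In Section~\ref{machine} we construct $F$, and in
Section~\ref{estimates} we estimate its action on covectors. Theorems~\ref{sl3} and~\ref{main} are proved in
Sections~\ref{generation} and~\ref{enlarging}, respectively. Section~\ref{negative} contains the applications to
extensions of groups, and Section~\ref{open} some questions.

\section{Algorithmic and arithmetic preliminaries}\label{prelim}

We shall use the halting problem in the following form.

\begin{lem}\label{conway}
There exist an even number $q$, disjoint sets $I,I'$ of odd numbers in $(0,q)$, an element $i_0\in I$, rational numbers
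$a_i>3$ for $i\in I\cup I'$, and a computable sequence of positive integers $r_x\equiv i_0 \pmod q$, with the following
properties. The number $a_ir$ is an odd integer whenever $r\equiv i\pmod q$. Moreover, for the partial map $\Theta$ given
by $\Theta(r)=a_ir$ when $r>0$ and $r\equiv i\in I$:
\begin{itemize}
\item[(i)] the orbit of $r_x$ either reaches a class in $I'$ (we say that $x$ \emph{halts}) or is infinite, and the set
$\mathcal H$ of halting $x$ is recursively enumerable and not recursive;
\item[(ii)] if $x$ does not halt, then $r_x$ is the only positive integer congruent to $i_0$ whose orbit meets that of
$r_x$.
\end{itemize}
\end{lem}

\demo Take a register machine with non-recursive halting set~\cite{Min}. We may assume that it never returns to its
initial instruction, that it begins by copying its input register (restoring it), and that it never touches that
register again. Assign distinct odd primes to the instructions and to the registers, and take one spare odd prime. By
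Dirichlet's theorem, we can choose the prime $\pi$ of the input register to be $1$ modulo all the others. Let $q$ be
twice the product of all these primes.

Encode a configuration by the prime of its instruction, times the register primes raised to the register values, times
any power of the spare prime. The class modulo $q$ determines the instruction and the empty registers. So, one step of
the machine multiplies the code by a rational number depending only on this class, and a power of the spare prime makes
it bigger than $3$. Let $I'$ consist of the classes of the stop instruction, with $a_i=5$, and $I$ of those of the other
instructions. Put $r_x=\pi_0\pi^x$, where $\pi_0$ is the prime of the initial instruction. This gives (i).

The map $\Theta$ preserves the total exponent of the instruction primes, and also the largest divisor coprime to $q$.
Hence, a number as in (ii) equals $r_{x'}$ for some $x'$. The exponent of $\pi$ is eventually $x$ on one orbit and $x'$
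on the other, so $x'=x$. \qed

We also need three known facts about $SL_3(\Z)$.

\begin{thm}\label{known}
\begin{itemize}
\item[(i)] {\rm(\cite{Lub})} A subgroup of $SL_3(\Z)$ mapping onto $SL_3(\Z/5\Z)$ is Zariski dense.
\item[(ii)] {\rm(\cite{MVW})} The closure of a Zariski dense subgroup of $SL_3(\Z)$ in the congruence topology contains a
principal congruence subgroup.
\item[(iii)] {\rm(\cite{BMS,Tits})} The six elementary matrices $E_{ij}(N)$ generate a group containing the principal
congruence subgroup of level $N^2$.
\end{itemize}
\end{thm}

\section{A counter machine in $SL_3(\Z)$}\label{machine}

\subsection{The matrices}

Let $K=\Q(\sqrt2)\subset\R$, with conjugation $z\mapsto\bar z$, and let $u=1+\sqrt2$, so that $\bar u=-1/u$. We give
$\R^3$ the rational structure $\{(z,r,\bar z)\mid z\in K,\ r\in\Q\}$, which all the matrices below preserve. For
$a,b\in\R^2$ put
 $$
a\cdot b=(a_1b_1,\ a_1b_2+a_2b_1,\ a_2b_2).
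 $$
Let $f=(1,-1,1)$; its kernel is $(1,1)\cdot\R^2$. Let $\lambda$ be a large power of $u^2$, to be chosen later, and put
 $$
b_m=(\lambda^m,\lambda^{-m}),\qquad h=\frac1{\sqrt2}\begin{pmatrix}1&u\\ u^{-1}&-1\end{pmatrix},\qquad
A=\operatorname{diag}(\lambda^2,1,\lambda^{-2}).
 $$
A pair of odd integers $(m,n)$, the \emph{counters}, will be stored in the vectors
 $$
v(m,n)=b_m\cdot hb_n \qquad\text{and}\qquad v^\circ(m,n)=A^{-m}v(m,n).
 $$
Writing $hb_n=(a_1,a_2)$, we have $v^\circ(m,n)=(1,1)\cdot(\lambda^{-m}a_1,\lambda^ma_2)\in\ker f$. Consider
 $$
S=-\frac12\begin{pmatrix}1&u&u^2\\ 2u^{-1}&0&-2u\\ u^{-2}&-u^{-1}&1\end{pmatrix},\quad
D=\begin{pmatrix}\lambda^{-2}&0&0\\ \lambda^{-2}-1&1&\lambda^2-1\\0&0&\lambda^2\end{pmatrix},\quad
G=\begin{pmatrix}g&-1&-u\\-1&g&-1\\u^{-1}&-1&g\end{pmatrix}
 $$
and, for $\kappa\in K$, the transvection $T(\kappa)=1+c(\kappa)f$, where
$c(\kappa)=(1,1)\cdot(\kappa,\bar\kappa)$. We have $h^2=1$ and $S(a\cdot b)=-ha\cdot hb$. Hence $S^2=1$, $\det S=1$, and
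 \begin{equation}\label{moves}
Sv(m,n)=-v(n,m),\qquad T(\kappa)v^\circ(m,n)=v^\circ(m,n),\qquad Dv^\circ(m,n)=v^\circ(m+2,n).
 \end{equation}
Note also that $fD=f$. The matrix $G$ serves to test the equation $n=3m$. With $t=\lambda^m$ we have
$fA^{-m}(G-g)=(t^2/u+1,\ -t^2-t^{-2},\ 1-ut^{-2})$. The value of this covector at $v(m,n)$ is
$a_1(t^3/u-t^{-3})-a_2(t^3+ut^{-3})$, which gives
 \begin{equation}\label{lock}
fA^{-m}Gv(m,n)=\sqrt2\,(\lambda^{3m-n}-\lambda^{n-3m}).
 \end{equation}

We call $S$, $G$, $G^{-1}$, $GS$ and $SG^{-1}$ the \emph{outer matrices}. Fix the integer $g$ so large that their first
and third rows have no zero entries, and that $\beta=(g/u-1)/\sqrt2$ is bigger than $\sqrt2$. Then fix $\theta_+\in K^*$
such that none of these rows vanishes on $(\theta_+,\bar\theta_+,0)$ or on $(0,\theta_+,\bar\theta_+)$.

\subsection{The graph}

We now construct a finite graph whose oriented edges are labelled by matrices. An edge read backwards carries the inverse
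label, and the matrix of a path is the product of its labels, from right to left. The labels involve two positive
integers $d$ and $B_0$, to be chosen later.

A \emph{circle} is a cycle of two consistently oriented edges, both labelled $A$. One of its vertices is called
\emph{outer}, and the other \emph{inner}. A \emph{gadget} consists of a first circle, a second circle, and an edge (the
\emph{bridge}) from the inner vertex of the first to that of the second. There are four kinds of gadgets, according to
the label of the bridge:
 $$
\begin{array}{llll}
\text{\emph{small}:}& T(u/d), &\qquad \text{\emph{big}:}& T(d^{10}\theta)\ \text{ for some }\theta\in K^*,\\[2pt]
\text{\emph{adding}:}& T(d^{10}\theta_+/\lambda)\,D, &\qquad \text{\emph{lock}:}& T(d^{10}B_0).
\end{array}
 $$
The first three kinds are \emph{ordinary}. If $T(\kappa)$ is the transvection in the label, the \emph{weight} of the
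gadget is $\kappa/(2u^2)$; for a lock, we multiply this by $(GS)_{31}(SG^{-1})_{31}/S_{31}^2$. A family of gadgets is
\emph{balanced} if the product of their weights is a power of $\lambda$.

Gadgets are the oriented edges of a \emph{control graph}, whose vertices we call \emph{nodes}. A node meets at most one
incoming ordinary gadget, at most one outgoing ordinary gadget, and at most one lock. It is realized as an edge labelled
$S$, from a left vertex to a right vertex. The left vertex is identified with the outer vertex of the second circle of
the incoming ordinary gadget. The right vertex is identified with the outer vertex of the first circle of the outgoing
one. An incoming (outgoing) lock is attached by an edge labelled $G$, from the left (right) vertex to the outer vertex of
its second (first) circle. The control graph has the following parts.

\begin{itemize}
\item \textbf{The cycles.} A \emph{block} is a path of $44$ ordinary gadgets, assigned alternately to two counters $X$
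and $Y$, beginning with $X$. Each counter gets one gadget which is adding or big with $\theta=1$, one further big gadget,
and $20$ small ones. The $\theta$ of the further big gadget is chosen to make these $22$ gadgets balanced. For
$i\in I\cup I'$ we take a cycle $C_i$ of blocks, with an \emph{entry} node and an \emph{exit} node at ends of blocks. The
arc from the entry to the exit has $(a_i-3)i/2$ adding gadgets for $X$, and $(3a_i-1)i/2$ for $Y$. The other arc has the
same numbers with $q-i$ in place of $i$. All four numbers are positive integers.

\item \textbf{The hub.} This is a path of big and small gadgets. It passes first through an \emph{arrival} node for each
$i\in I$, and then through a \emph{departure} node for each $i\in(I\cup I')\setminus\{i_0\}$. A lock goes from the exit
of $C_i$ to its arrival node, and another from its departure node to the entry of $C_i$, whenever these nodes exist.
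Between the last arrival and the first departure we put one big and $30$ small gadgets, balanced together with two locks.
Between any other two consecutive such nodes we put a balanced family of two big and $20$ small gadgets.

\item \textbf{The root.} Take a big gadget with $\theta=1$ and delete its first circle. The free end $o$ of its bridge
is the \emph{root}. This gadget leads to a node, from which a lock goes to the entry of $C_{i_0}$.

\item \textbf{The tail.} This is a path of small gadgets, with one node for each $i\in I'$, at even distances, receiving
a lock from the exit of $C_i$. After them come twelve further nodes. At the $j$-th one we attach the first circle of an
outgoing lock, with a loop labelled $R_j$ at its inner vertex. The tail ends with the first circle of an ordinary gadget,
whose inner vertex $o'$ carries a loop labelled $T(d^{10})$.
\end{itemize}

In each balanced family the powers of $d$ cancel. So, the numbers $\theta$ do not depend on $d$ or $\lambda$.

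\subsection{The lattice and the group}

Let $V_1=\{(z,r,\bar z)\mid z\in\Z[\sqrt2],\ r\in\Z\}$ and $V_0=V_1\cap SV_1$. Since $Sc(u)=-c(u)$, we have
$c(u)\in V_0$. Fix an integer $k_0>0$ with $k_0\,End(V_1)\subseteq End(V_0)\cap End(GV_0)$.

Fix $w\in V_0$ such that $f(w)$ generates $f(V_0)$, and let $p=c(1)=(1,2,1)$ and $p'=(0,1,1)$. Then $p,p',w$ is a basis
of $\R^3$. Let $y_0=w+p$, and define $\varphi_*$ by $\varphi_*(p)=\varphi_*(p')=1$ and $\varphi_*(y_0)=0$. Fix
$\varepsilon>0$ so small that the open cone
 $$
\Xi=\{\xi \mid |\xi(p)|>\varepsilon|\xi|\}
 $$
contains the covectors $\varphi_*$ and $p'\times w$.

Next we fix $B_0$, large in terms of $g$ and $k_0$ as required in Lemma~\ref{defect}. This determines the numbers
$\theta$. Finally, let $\mu$ be a very large power of $u^2$ such that
 $$
d=(\mu-\mu^{-1})/(\sqrt2\,k_0)
 $$
is an integer divisible by $k_0$ and by the denominators of $\theta_+$ and of all the $\theta$. Put $\lambda=\mu^2$.

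Since $\lambda-1=\sqrt2\,k_0d\mu$, the matrix $A$ and the labels of all bridges other than the small ones lie in
$1+k_0d\,End(V_1)$. So, they preserve both the lattice
 $$
\Lambda=V_0+\Z\,c(u)/d
 $$
and the lattice $G\Lambda$. The matrices $S$ and $T(u/d)$ preserve $\Lambda$ as well. Provided $R_j\in SL(G\Lambda)$, the
matrices of the closed paths at $o$ therefore form a finitely generated subgroup $F$ of $SL(\Lambda)\cong SL_3(\Z)$.

It remains to choose the $R_j$. Let $f'=(1,1,1)$ and $p''=(1,-2,1)$. Every congruence class in $SL(G\Lambda)$ is Zariski
dense, so it contains an element $r$ with $f(rp'')\neq0\neq f'(r^{-1}p)$. For highly divisible $n$, the matrix
$R=(1+npf)\,r\,(1+np''f')$ lies in the same class. As $n\to\infty$, $R$ and $R^{-1}$ tend projectively to $pf'$ and
$p''f$, and $f'(p)$ and $f(p'')$ are non-zero. So, we can arrange that all positive (negative) powers of $R$ pull back
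every covector near $e_1^*$ or $e_3^*$ to a multiple of a covector within $d^{-3}$ of $f'$ (of $f$).

Take all the $R_j$ of this form. Choose the classes of $R_1,\dots,R_6$ so that the corresponding six elements of $F$
generate $SL_3(\Z/5\Z)$. By Theorem~\ref{known}, the closure of the group they generate contains the principal
congruence subgroup of some level $N$. Now choose $R_7,\dots,R_{12}$ so as to generate $SL_3(\Z/N\Z)$. In this way,
\emph{$F$ is Zariski dense, and dense in the congruence topology.}

\subsection{Legal paths}

A \emph{syllable} of a reduced path is a maximal non-trivial subpath contained in a circle. Its matrix is $A^j$ for some
$j\neq0$, its \emph{exponent}. The pieces of path between syllables are the \emph{junctions}. A junction between outer
vertices carries an outer matrix, and any other junction is a bridge or a non-zero power of a loop. Thus, a non-trivial
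reduced closed path at $o$ has matrix
 \begin{equation}\label{path}
J_lA^{j_l}J_{l-1}\cdots J_1A^{j_1}J_0,\qquad J_0=J_l^{-1}=T(d^{10}).
 \end{equation}

Fix an input $x$, and follow the vector $v_x=v^\circ(3r_x,r_x)$ along a reduced path starting at $o$. A \emph{state} with
counters $(m,n)$ is, up to sign, one of the following vectors: $v(m,n)$ at an outer vertex or $v^\circ(m,n)$ at an inner
vertex of an ordinary gadget; $Gv(m,n)$ at an outer vertex of a lock; or $A^{-m}Gv(m,n)$ at an inner vertex of a lock,
provided $n=3m$. A syllable starting with a state is \emph{legal} if its exponent is $-m$ (from an outer vertex) or $m$
(from an inner one) and, when it lies in a lock, $n=3m$. A path is \emph{legal} if all its syllables are.

By~(\ref{moves}) and~(\ref{lock}), a legal path carries states to states, and it runs through whole gadgets without
backtracking in the control graph. Passing through a node interchanges the counters. An adding gadget adds $\pm2$ to the
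first counter, according to the direction of travel. A lock can be passed only when the second counter is three times the
first.

\begin{lem}\label{legal}
If $x$ halts, there is a legal path from $o$ to $o'$. If $x$ does not halt, every legal path from $o$ satisfies the
following.
\begin{itemize}
\item[(i)] It does not reach the tail, and it does not return to the bridge at the root.
\item[(ii)] It changes direction in the control graph at most three times. The counters change sign at most twice, and
they are positive in the locks and in the hub.
\item[(iii)] The number of its syllables with any given exponent is bounded by a constant depending only on the control
graph.
\end{itemize}
\end{lem}

\demo Legal paths are reduced paths in the graph whose vertices are nodes together with values of the counters. In this
graph, $C_i$ lifts to bi-infinite lines, on which $(X,Y)$ moves in the direction $(a_i-3,\,3a_i-1)$. The lock at the
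entry is open when $X=3Y$, and the lock at the exit when $Y=3X$. So, each line has at most one open entry and at most one
open exit. Starting at an open entry $(3r,r)$, the values at the exit node are
 $$
\big(3r+(a_i-3)t,\ \ r+(3a_i-1)t\big),\qquad t\equiv i \pmod q,
 $$
and here $Y=3X$ means $t=r$. Hence, this line has an open exit if and only if $r\equiv i$, and the counters there are
$(a_ir,3a_ir)$.

There is one copy of the hub for each pair of counters $\{r,3r\}$. By our choice of parities, all its locks are open. The
copy $r$ is joined by a line to the copy $\Theta(r)>r$ if $r\equiv i\in I\setminus\{i_0\}$, and to the tail if
$r\equiv i\in I'$. The root with parameter $r\equiv i_0$ is joined to the copy $\Theta(r)$. All other lines are attached
at one place at most. So, this graph is a forest, and the first assertion and (i) follow from Lemma~\ref{conway}.

A reduced path from the root first moves forwards, through copies of the hub with increasing $r$. It may then move
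backwards, through copies with decreasing $r$, and it may finally enter a line and follow it in either direction. This
gives (ii). In each of these stages both counters are monotone, and each of them changes after boundedly many gadgets.
This gives (iii). \qed

\section{Estimates}\label{estimates}

From now on, the constants implicit in $O$, $\lesssim$ and $\asymp$ are independent of $\mu$, of $x$, of the counters and
of the paths, and $\mu$ is large in terms of them. A subscript $\mu$ allows a constant to depend on $\mu$. Thus,
$d\asymp\mu$ and $\lambda\asymp d^2$. We say that a real number $z$ has \emph{integral size} if $|z|\asymp\mu^j$ for some
$j\in\Z$.

\subsection{Pulling back covectors}

The \emph{standard} covectors at an outer vertex are the first and third rows of the outer matrices. At an inner vertex,
they are $f$, $f'$, and the first and third rows of $T(\pm u/d)$. Each standard covector has norm $\asymp1$, and each of
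its entries has absolute value $\asymp1$ or $\asymp1/d$. A covector is \emph{admissible} at a vertex if a multiple of it
lies within $d^{-2}$ of a standard covector there. At the root, admissible means lying in $\Xi$.

Consider a reduced path made of syllables and junctions, with a covector at its end. Write $\psi_i$ for the pull-back to
the end of the $i$-th syllable, so that the pull-back to its beginning is $\varphi_i=\psi_iA^{j_i}$, and
$\psi_{i-1}=\varphi_iJ_{i-1}$. Let $\sigma_i=1$ if $j_i>0$ and $\sigma_i=3$ if $j_i<0$, and put
$\rho_i=\varphi_i(e_{\sigma_i})$.

\begin{lem}\label{pull}
Suppose that the path ends at the root or with a syllable, and that the final covector is admissible. Then all the
$\psi_i$ with $i\geqslant1$ are admissible, and:
\begin{itemize}
\item[(i)] $\varphi_i=\rho_i\big(e_{\sigma_i}^*+O(d\lambda^{-2|j_i|})\big)$, and $|\varphi_i|/|\psi_i|$ is
$\asymp\lambda^{2|j_i|}$ or $\asymp\lambda^{2|j_i|}/d$;
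\item[(ii)] a multiple of $\psi_{i-1}$ lies within $O(d^{-3})$ of a standard covector, which is $f$ when $J_{i-1}$ is a
bridge other than a small one. Unless $J_{i-1}$ is a power of a loop, $|\psi_{i-1}|/|\varphi_i|$ has integral size.
\end{itemize}
\end{lem}

\demo We use descending induction. For $\xi\in\Xi$, the covector $\xi T(-d^{10})=\xi-d^{10}\xi(p)f$ is a multiple of
$f+O(d^{-10})$, which starts the induction at the root. If $\psi_i$ is admissible, (i) is immediate, and its error term
is $O(d^{-3})$. This gives (ii) for outer matrices and small bridges. For big bridges, bridges of locks and powers of
$T(d^{10})$, we have $\varphi_iT(\kappa)=\varphi_i+\varphi_i(c(\kappa))f$ and
$|\varphi_i(c(\kappa))|\asymp|\kappa||\varphi_i|$. The powers of $R_j$ satisfy (ii) by construction.

For an adding bridge, $\psi_{i-1}=\varphi_iD+\psi_i(A^jc)f$, where $j=j_i$ and $c=c(d^{10}\theta_+/\lambda)$. Now,
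 $$
A^jc=d^{10}\,b_j\cdot(\theta_+\lambda^{j-1},\ \bar\theta_+\lambda^{1-j})
 $$
has norm $\asymp d^{10}\lambda^{|j|+|j-1|}$. Up to $O(\lambda^{-2})$, its direction is $e_1$ or $e_3$ if $j\neq1$, and
$(\theta_+,\bar\theta_+,0)$ if $j=1$. In the last case the syllable ends at an outer vertex, and the choice of $\theta_+$
applies. So, in all cases $|\psi_i(A^jc)|/|\varphi_i|$ has integral size and is $\gtrsim d^{9}/\lambda\asymp d^7$. Since
$\|D\|\asymp d^4$, we get (ii). The inverse of this bridge is $D^{-1}-c(d^{10}\theta_+\lambda)f$. It is treated in the
same way, with $j=-1$ and $(0,\theta_+,\bar\theta_+)$ as the special case. \qed

The next lemma is the reason for balancing the gadgets.

\begin{lem}\label{exact}
Suppose that $x$ does not halt, that the first $k$ syllables of the path~{\rm(\ref{path})} are legal, and that the final
covector lies in $\Xi$. Then $|\psi_0|/|\psi_k|$ has integral size.
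\end{lem}

\demo By Lemma~\ref{pull}, it is enough to treat $\rho_1/\rho_k$, and each single quotient $\rho_i/\rho_{i+1}$ has
integral size. The four corner entries of $J_i$ have integral size and are $\gtrsim\|J_i\|/\lambda^2$. Since
$\rho_i=\lambda^{2|j_i|}\varphi_{i+1}(J_ie_{\sigma_i})$, we get
 $$
\rho_i/\rho_{i+1}=\lambda^{2|j_i|}\,(J_i)_{\sigma_{i+1}\sigma_i}\,\big(1+O(\lambda^{3-2|j_{i+1}|})\big).
 $$
By Lemma~\ref{legal}~(iii), only boundedly many indices have $|j_{i+1}|=1$, and the errors at the other indices have sum
$O(\lambda^{-3})$. So, it remains to see that $\prod_i(J_i)_{\sigma_{i+1}\sigma_i}$ has integral size. Here we may ignore
signs, powers of $\lambda$, and boundedly many factors.

A bridge involving $T(\kappa)$, crossed in either direction, contributes $\kappa$ if its counter is positive, and
$\bar\kappa$ if it is negative. A junction $S$ between gadgets whose counters have signs $\delta,\delta'=\pm1$
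contributes $u^{-\delta-\delta'}/2$. Distributing these factors, each ordinary gadget contributes its weight when its
counter is positive, and the conjugate of its weight otherwise. A lock passed without a change of direction has $GS$ and
$SG^{-1}$ in place of two junctions $S$, and so it also contributes its weight.

By Lemma~\ref{legal}~(ii), all but boundedly many of the gadgets in the path can be grouped into blocks on which both
signs are constant, and complete passages lock--hub--lock. Each such group contributes a power of $\lambda$. \qed

\subsection{The first illegal syllable}

Say that a vector is \emph{axial} if it equals $z(e_i+O(\lambda^{-2}))$ for some $i$ and some $z$ of integral size.

\begin{lem}\label{axial}
Let $m,n$ be odd, and let $y=v(m,n)$ or $y=Gv(m,n)$. Then $|y|\asymp\lambda^{|m|+|n|}$, and $A^jy$ is axial for every
$j\neq0$, with at most one exception $j_*$. For $v(m,n)$ we have $j_*=-m$. For $Gv(m,n)$ there is no exception if $mn<0$.
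If $mn>0$, then either $|n|>|m|$ and $j_*=-m$, or else $j_*=-n$ and $|f(A^{j_*}y)|\asymp|A^{j_*}y|\asymp|y|$.

Moreover, every state $y$ has norm $\asymp\lambda^{|m|+|n|}$, and all its coordinates are $\gtrsim1/|y|$ in absolute
value.
\end{lem}

\demo Changing the signs of $m$ and $n$ interchanges the first and third coordinates and conjugates their coefficients.
So, assume $m>0$. The coordinates of $v(m,n)$ have sizes $\lambda^{|n|}(\lambda^m,\lambda^m,\lambda^{-m})$. Up to factors
$1+O(\lambda^{-2})$, the coordinates of $Gv(m,n)$ are
 $$
\begin{array}{ll}
\frac1{\sqrt2}\,\lambda^{m-n}\,(gu+1,\ -g-u,\ 2)&\text{if }n<0,\\[5pt]
\Big(\frac{g-1/u}{\sqrt2}\,\lambda^{m+n},\ \ \beta\lambda^{m+n},\ \ \sqrt2\,\lambda^{m-n}+\beta\lambda^{n-m}\Big)\quad
&\text{if }n>0.
\end{array}
 $$
All the claims can be read from this. In particular, the leading term of $f(A^{-n}Gv(m,n))$ is
$(\sqrt2-\beta)\lambda^{m+n}$ if $0<n<m$, and $\sqrt2\,\lambda^{m+n}$ if $n=m$. \qed

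\begin{lem}\label{defect}
In the situation of Lemma~\ref{exact}, suppose that the $(k+1)$-st syllable is illegal. Let $y$ be the image of $v_x$ at
the end of the $k$-th syllable (with $y=v_x$ if $k=0$). Then $|\psi_k(y)|/|\psi_k|$ has integral size, and it is
$\gtrsim_\mu1/|y|$.
\end{lem}

\demo By Lemma~\ref{pull}~(ii), we may replace $\psi_k$ by $\varphi_{k+1}$ and $y$ by the state $J_ky$. Let $(m,n)$ be
its counters, and let $j=j_{k+1}$. If $A^jy$ is axial then, since $\psi_{k+1}$ is admissible,
$|\psi_{k+1}(A^jy)|/|\psi_{k+1}|$ has integral size and is $\gtrsim|A^jy|/d\gtrsim\lambda^{2|j|}/(d|y|)$. Now
Lemma~\ref{pull}~(i) gives the result.

By Lemma~\ref{axial}, the only other possibility is that the syllable enters a lock with $n\neq3m$ and $j=j_*$. It then
ends at an inner vertex, where a multiple of $\psi_{k+1}$ is close to $f$. If $|n|\leqslant|m|$, we conclude as before.
So, assume $mn>0$, $|n|>|m|$ and $j=-m$. Put $y'=A^{-m}y$, $\varphi=\varphi_{k+2}$ and $c=c(d^{10}B_0)$. Then
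$\psi_{k+1}=\varphi\pm\varphi(c)f$, so $|\psi_{k+1}|\asymp|\varphi(c)|$ and
 $$
\psi_{k+1}(y')/\varphi(c)=E\pm f(y'),\qquad\text{where }E=\varphi(y')/\varphi(c).
 $$
By~(\ref{lock}), $|f(y')|$ lies between $\lambda^{|n-3m|}$ and twice this number.

We claim that either $|E|\leqslant|f(y')|/2$, or $\varphi(y')/|\varphi|$ has integral size. If $j_{k+2}\neq m$, then
$A^{j_{k+2}}y'$ is axial, and the second alternative holds. If $j_{k+2}=m$, the path leaves the lock with the vector
$Gv(m,n)$, and enters an ordinary circle with a state. If the syllable there is illegal, the first paragraph gives the
second alternative again. If it is legal, its exponent has absolute value at least $|m|$, and Lemma~\ref{pull}~(i) gives
$|\varphi(y')|/|\varphi|\lesssim d^2\lambda^{|n|-3|m|}$. Since $|\varphi(c)|\gtrsim d^{10}|\varphi|$, the first
alternative holds.

In the second alternative, $C^{-1}\mu^i\leqslant B_0|E|\leqslant C\mu^i$ for some integer $i$. The computation involved
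only the standard covectors, the outer matrices, Lemma~\ref{axial} and the ratio $d/\mu$. So, for large $\mu$, the
constant $C$ depends only on $g$ and $k_0$. We choose $B_0>2C$. Then either $|E|\leqslant|f(y')|/2$ or, $\mu$ being large,
$|E|\geqslant2|f(y')|$. In all cases, $E\pm f(y')$ has integral size and is $\gtrsim1$ in absolute value. Since
$|\varphi_{k+1}|\asymp\lambda^{2|m|}|\psi_{k+1}|$ and $\lambda^{2|m|}\lesssim|y|$, the proof is complete. \qed

\subsection{Pairs of covectors}

Let $\mathcal K$ be the set of covectors $\xi\gamma$, where $\xi\in\Xi$ and $\gamma$ is the matrix of a non-trivial
reduced closed path at $o$. By Lemma~\ref{pull}, their directions lie within $O(d^{-3})$ of $\pm f$. Since $f(p)=0$, we
have $\mathcal K\cap\Xi=\emptyset$.

Write $v=v_x$. Its direction is within $O(\lambda^{-2})$ of $p'$, so $\Xi$ contains a ball of radius $\asymp|\eta|$
around $\eta=v\times w$, and $|\eta|\asymp|v|$. Write $v=\chi v'$, with $\chi>0$ and $v'$ primitive in $\Lambda$, and
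complete $v'$ to a basis $v',w'$ of $\Lambda\cap\ker f$. Then $v',w,w'$ is a basis of $\Lambda$. Put $\zeta=w\times w'$
and $\Delta=|\zeta(v)|$.

\begin{prop}\label{pairs}
Suppose that $x$ does not halt. Let $\varphi,\varphi'\in\mathcal K$ have norm one, and put $s=\varphi(v)$,
$s'=\varphi'(v)$ and $\omega=\varphi'(w)\varphi(w')-\varphi'(w')\varphi(w)$. Then $s$ and $s'$ have integral size, and
 $$
\omega=\Delta\,\omega_0+O_\mu\big((\Delta+|\zeta|)(|s|+|s'|)\big),
 $$
where $\omega_0$ is zero or has integral size.
\end{prop}

\demo By Lemma~\ref{legal}~(i), every non-trivial reduced closed path has an illegal syllable. So, $s$ and $s'$ have
integral size by Lemmas~\ref{exact} and~\ref{defect}.

Let $k$ be maximal such that the paths defining $\varphi$ and $\varphi'$ coincide and are legal up to the end of their
$k$-th syllable. Let $\gamma$ be the matrix of this common part ($\gamma=1$ if $k=0$), and write $y=\gamma v$,
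$\varphi=\psi\gamma$ and $\varphi'=\psi'\gamma$. Note that $\det\gamma$ is $1$ or $\det G$. We claim that
 \begin{equation}\label{norms}
\|\gamma\|\lesssim_\mu\min(1/|\psi|,\,1/|\psi'|)\qquad\text{and}\qquad\|\gamma^{-1}\|\lesssim|y|\,\|\gamma\|.
 \end{equation}
This is clear for $k=0$. In general, we use that a linear form with no zeros on a ball of radius $r$ has absolute value
at least $r$ times its norm at the centre. By Lemma~\ref{pull}, all covectors $\xi$ in a ball of radius
$\asymp d^{-2}|\psi|$ around $\psi$ are admissible, and so they satisfy $|\xi\gamma|\asymp|\xi(\gamma w)|\neq0$. Hence
$\|\gamma\|\lesssim_\mu|\gamma w|\lesssim_\mu|\psi\gamma|/|\psi|$, and similarly for $\psi'$. The same argument applies to
the reverse path and the ball around $\eta$, with $e_1$ or $e_3$ in place of $w$. It gives
$\|\gamma^{-1}\|\lesssim|\eta\gamma^{-1}|/|\eta|\lesssim|y\times\gamma w|$, and~(\ref{norms}) follows.

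Put $\zeta'=\zeta\gamma^{-1}$. Then $\omega=\det(\zeta,\varphi',\varphi)=\det\gamma\,\det(\zeta',\psi',\psi)$, and
Cramer's rule gives
 $$
\det(\zeta',\psi',\psi)\,y=\zeta(v)\,\psi'\times\psi+s'\,\psi\times\zeta'+s\,\zeta'\times\psi'.
 $$
Taking norms and using~(\ref{norms}), we obtain
 $$
|\omega|=\Delta\,|\det\gamma|\,\frac{|\psi'\times\psi|}{|y|}+O_\mu\big(|\zeta|(|s|+|s'|)\big).
 $$

Suppose that the next syllable of one path, say the first, is illegal. Then $|\psi|/|y|\lesssim_\mu|s|$ by
Lemma~\ref{defect}, and $|\psi'|\lesssim_\mu1$ by~(\ref{norms}). So, we can take $\omega_0=0$.

Otherwise, the two paths leave an outer vertex by different junctions $J$ and $J'$, and $J'J^{-1}$ is an outer matrix.
Its first and third rows have no zero entries, so the standard covectors close to $\psi$ and $\psi'$ are not
proportional. Hence $|\psi'\times\psi|\asymp|\psi'||\psi|$. Finally, $|\psi|$, $|\psi'|$ and $|y|$ have integral size by
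Lemmas~\ref{exact} and~\ref{axial}. \qed

\section{The generation problem for $SL_3(\Z)$}\label{generation}

We keep the above notation. For a positive integer $N$, put
 $$
B=\lceil\chi\Delta\mu^{N+2/3}\rceil,\qquad B'=\lceil\chi\Delta\mu^{N+1/3}\rceil,\qquad
M=\begin{pmatrix}1&B&0\\B'&0&1\\0&-1&0\end{pmatrix}.
 $$
We regard $M$ as an isomorphism $\Lambda^*\to\Lambda$, written in the basis $v',w,w'$ and its dual. Thus,
 \begin{equation}\label{form}
\varphi'(M\varphi)=\omega+\chi^{-1}B\,s'\varphi(w)+\chi^{-1}B'\,s\,\varphi'(w)+\chi^{-2}ss'
 \end{equation}
for all covectors $\varphi,\varphi'$. For $\gamma\in F$, define $\gamma^*\in SL(\Lambda)$ by
$\gamma^*(M\xi)=M(\xi\gamma^{-1})$. This is a homomorphism; let $F^*$ be its image. Fix a free basis of the fundamental
group of our graph at $o$, and let $S_x$ consist of its images in $F$ and in $F^*$. Put $H_x=\langle S_x\rangle$.

Let $\Omega$ be the set of vectors on which no $\xi\in\Xi$ vanishes. For $y\in\Omega$, and also for $y$ near $y_0$, we
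have $|\eta(y)|\asymp|\eta||y|$. In coordinates, $M^{-1}y=(y_1+By_3,\ -y_3,\ y_2-B'y_1-BB'y_3)$, and $\eta$ is a multiple
of the third dual basis vector. So, for large $N$,
 \begin{equation}\label{back}
M^{-1}y\in\Xi\quad\text{for all $y\in\Omega$ and all $y$ near $y_0$.}
 \end{equation}
Here and below, the bounds required of $N$ involve only $v$, $w'$, $\chi$ and constants independent of $x$. Hence, we can
choose $N$ as a computable function of $x$. The sequence $S_x$ is then computable, and Theorem~\ref{sl3} follows from the
next two propositions.

\begin{prop}\label{free}
If $x$ does not halt, then $S_x$ freely generates $H_x$. Moreover, there are neighbourhoods of $\varphi_*$ and $y_0$ on
which $\varphi'(\gamma y)\neq0$ for every $1\neq\gamma\in H_x$.
\end{prop}

\demo First, we show that $\varphi'(M\varphi)\neq0$ for $\varphi,\varphi'\in\mathcal K$, which we may take of norm one.
We have $|\varphi(w)|\asymp|\varphi'(w)|\asymp1$. By~(\ref{form}) and Proposition~\ref{pairs},
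$\varphi'(M\varphi)/\Delta$ is the sum of $\omega_0$, two terms of sizes
 $$
\asymp\mu^{N+2/3}|s'|\qquad\text{and}\qquad\asymp\mu^{N+1/3}|s|,
 $$
and an error which, for large $N$, is negligible with respect to the bigger of these two. Now $s$ and $s'$ have integral
size, and so does $\omega_0$ unless it is zero. So, the largest of the three terms exceeds the other two by a factor
$\gtrsim\mu^{1/3}$, and the sum is not zero.

Let $\gamma$ be the matrix of a non-trivial reduced closed path. For $\xi\in\Xi$ and $\varphi\in\mathcal K$, we have just
seen that $\xi(\gamma M\varphi)\neq0$. Together with~(\ref{back}), this gives
 $$
\gamma(M\mathcal K)\subseteq\Omega\qquad\text{and}\qquad\gamma^*\Omega\subseteq M\mathcal K.
 $$
If $y$ is near $y_0$, then $\gamma y\in\Omega$ because $f(y_0)\neq0$, and $\gamma^*y\in M\mathcal K$ by~(\ref{back}).
Hence, every non-trivial reduced word in $S_x$ sends $y$ into $\Omega\cup M\mathcal K$.

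Let $\varphi'$ be near $\varphi_*$. It has no zeros on $\Omega$, since it lies in $\Xi$. It has no zeros on $M\mathcal K$
either: now $|s'|\asymp|v|$ and $|s|=O(d^{-3}|v|)$, so the second term of~(\ref{form}) dominates for large $N$. Since
$\varphi_*(y_0)=0$, no non-trivial reduced word is the identity, and both assertions follow. \qed

\begin{prop}\label{all}
If $x$ halts, then $H_x=SL(\Lambda)$.
\end{prop}

\demo Let $\gamma$ be the matrix of a legal path from $o$ to $o'$. Then $F$ contains the transvection
$\tau=\gamma^{-1}T(d^{10})\gamma=1+c_1\ell_1$, where $\ell_1=f\gamma$. Since $\gamma v$ is a state at an inner vertex,
$\ell_1(v)=0$. No $\xi\in\Xi$ vanishes on $c_1$, because otherwise $\xi=\xi\tau\in\Xi\cap\mathcal K$. So, $c_1\in\Omega$.

We have $\tau^*=1+c_2\ell_2$, where $c_2=M\ell_1$ and $\ell_2(M\xi)=-\xi(c_1)$. By~(\ref{form}) and~(\ref{back}),
respectively,
 $$
\ell_1(c_2)=\ell_1(M\ell_1)=0\qquad\text{and}\qquad\ell_2(c_1)=-(M^{-1}c_1)(c_1)\neq0.
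 $$
Thus, in a suitable rational basis beginning with $c_2,c_1$, the elements $\tau^*$ and $\tau$ are non-trivial elementary
matrices in positions $(1,2)$ and $(2,3)$. They generate a lattice in the unipotent group of a rational flag. Since $F$
is Zariski dense, it moves this flag to an opposite one. In a rational basis adapted to both flags, $H_x$ contains all
the $E_{ij}(n)$ for some $n>0$. By Theorem~\ref{known}~(iii), $H_x$ contains a congruence subgroup of $SL(\Lambda)$. But
$F$ is dense in the congruence topology, so $H_x=SL(\Lambda)$. \qed

\section{Enlarging the ambient group}\label{enlarging}

In this section we prove Theorem~\ref{main}. The idea is to adjoin to $H_x$ a generating set of $\Gamma$, after
conjugating its members by different elements of $SL_3(\Z)$. When $x$ halts, these conjugations can be undone.

A \emph{flag} of $\R^3$ will be written as a pair $(y,\varphi)$ of a unit vector and a unit covector with
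$\varphi(y)=0$. Limits of matrices are taken projectively.

\begin{lem}\label{rep}
For $\mathbf G$ as in Theorem~\ref{main}, there exist a $\Q$-morphism $SL_3\to\mathbf G$, injective on real points, and an
irreducible real representation $\varrho$ of $\mathbf G$, with the following properties.
\begin{itemize}
\item[(i)] If $a\in SL_3(\R)$ has three distinct positive eigenvalues, then $\varrho(a)$ has a simple eigenvalue of
strictly largest modulus.
\item[(ii)] If $\gamma_n\in SL_3(\R)$, and both $\gamma_n$ and $\gamma_n^{-1}$ tend to $y\varphi$, then
$\varrho(\gamma_n)$ tends to a matrix of rank one depending only on the flag $(y,\varphi)$.
\end{itemize}
\end{lem}

\demo By~\cite[7.2]{BT}, a maximal $\Q$-split torus of $\mathbf G$ is a maximal torus of a split $\Q$-subgroup, whose
roots are the non-multipliable relative roots. This root system is irreducible, of rank at least two, and not $B_2$. So,
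it contains a closed subsystem $A_2$: take two simple roots joined by a single bond, or the long roots of $G_2$. This
gives the morphism.

Let $\alpha$ be the highest root of this $A_2$. By~\cite[\S12]{BT}, there is an irreducible $\Q$-representation $\varrho$
whose extreme relative weights are the Weyl conjugates of a positive multiple of $\alpha$, each with multiplicity one.
The other weights lie in their convex hull. A conjugate of $\alpha$ outside $A_2$ pairs to $0$ or $\pm1$ with each coroot
of $A_2$. So, its value on $\operatorname{diag}(t_1,t_2,t_3)$ is $1$ or some $t_i^{\pm1}$, whereas $\alpha$ takes the
value $t_1/t_3$. Hence, the multiple of $\alpha$ is the unique largest weight when $t_1>t_2>t_3>0$, and its ratio to every
other weight tends to infinity with $\min(t_1/t_2,t_2/t_3)$. This gives (i).

In (ii), both ratios of consecutive singular values of $\gamma_n$ tend to infinity. The flags given by the two orthogonal
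factors of its Cartan decomposition converge to limits determined by $(y,\varphi)$. So, (ii) follows too. \qed

\noindent{\it Proof of Theorem~\ref{main}. } We identify $SL_3(\R)$ with its image. The group $\Gamma$ is finitely
generated and Zariski dense, and $L=SL_3(\Z)\cap\Gamma$ has finite index in $SL_3(\Z)$. By Schreier's method, we compute
from $S_x$ a generating tuple $S'_x$ of $H_x\cap L$, which is a free basis when $x$ does not halt. Consider all the tuples
 \begin{equation}\label{tuples}
(S'_x,\ g_1u_1g_1^{-1},\dots,g_ru_rg_r^{-1}),\qquad\text{where }g_i\in L\text{ and }\langle u_1,\dots,u_r\rangle=\Gamma.
 \end{equation}
They can be recursively enumerated. If $x$ halts, then $S'_x$ generates $L$, and all of them generate $\Gamma$. We shall
show that, if $x$ does not halt, one of them is a free basis. An algorithm as in the statement would then enumerate the
complement of $\mathcal H$, which is impossible.

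So, suppose that $x$ does not halt. By Proposition~\ref{free} and the remark on linear forms used for~(\ref{norms}), there
are $\delta>0$ and a non-empty open set $U$ of flags such that $|\varphi'(\gamma y)|\geqslant\delta\|\gamma\|$ for all
$(y,\varphi),(y',\varphi')\in U$ and all $1\neq\gamma\in H_x$. The lattice $L$ acts minimally on flags. So, it contains an
element $a$ with three distinct positive eigenvalues whose repelling flag $(y_-,\varphi_-)$ lies in $U$. If
$(y_+,\varphi_+)$ is its attracting flag, then $a^n\to y_+\varphi_-$ and $a^{-n}\to y_-\varphi_+$. Let $P$ be the matrix of
rank one associated with $(y_+,\varphi_+)$ in Lemma~\ref{rep}~(ii).

We now choose generators of $\Gamma$. Since $\mathbf G$ is connected and $\varrho$ is irreducible, $a$ has a conjugate
$z$ in $\Gamma$ such that $\varrho(z^{\pm k})$ tend to projections $P_\pm$ of rank one with $PP_\pm\neq0\neq P_\pm P$. The
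conditions
 $$
P_+\varrho(\gamma)P_+\neq0\qquad\text{and}\qquad P_-\varrho(\gamma^{-1})P_-\neq0
 $$
define a non-empty Zariski open set, so every element of $\Gamma$ is a product of two elements satisfying them. Take a
finite generating set of such elements $\gamma$, and let $u_1,\dots,u_r$ be the elements $z^k\gamma z^k$, together with
$z^k$. They generate $\Gamma$. For large $k$, the images of all their positive powers are as close as we wish to $P_+$,
and those of their negative powers to $P_-$.

Choose $g_0=1,g_1,\dots,g_r\in L$ sending $(y_-,\varphi_-)$ to pairwise opposite flags in $U$, and let
 $$
\Sigma=\{g_i^{-1}\gamma g_j\mid\gamma\in H_x\cap L,\ \text{with }\gamma\neq1\text{ or }i\neq j\}.
 $$
This set is closed under inversion, and $|\varphi_-(\sigma y_-)|/\|\sigma\|$ is bounded below for $\sigma\in\Sigma$. Hence
$a^n\sigma a^{-n}\to y_+\varphi_+$ and $\varrho(a^n\sigma a^{-n})\to P$, uniformly on $\Sigma$. Since $PP_\pm$ and
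$P_\pm P$ are non-zero, for large $k$ and $n$ every alternating product of elements of $a^n\Sigma a^{-n}$ and non-zero
powers of the $u_i$ has image close to a matrix of rank one. In particular, it is not the identity.

Consider the tuple~(\ref{tuples}) built from the $g_i$ and the generators $a^{-n}u_ia^n$. A non-trivial reduced word in
this tuple becomes one of these alternating products after conjugation by $a^n$. So, the tuple is a free basis.

For the last sentence of the theorem, note that $\Gamma$ contains $\Z^2$, so its free subgroups have infinite index, and
that generation can be decided by finitely many membership tests. \qed

\section{Negative results for extensions}\label{negative}

The \emph{coset intersection problem} of~\cite{BMV} asks whether two cosets of finitely generated subgroups, given by
generators, have a common element. Taking one subgroup to be trivial, we get the uniform membership problem. This answers
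the last part of Question~8 in~\cite{BMV}.

\begin{cor}
The coset intersection problem for $GL_3(\Z)$ is unsolvable. In fact, no algorithm decides whether a finitely generated
subgroup of $SL_3(\Z)$ contains $\operatorname{diag}(-1,-1,1)$.
\end{cor}

\demo This matrix has order two, so it belongs to $H_x$ if and only if $x$ halts. \qed

For a $k$-tuple $\mathbf s$ in $GL_3(\Z)$, write $\Z^3\rtimes_{\mathbf s}F_k$ for the extension in which a basis of the
free group $F_k$ acts as $\mathbf s$. The isomorphism problem for [free abelian]-by-free groups was known to be unsolvable,
by arguments based on $F_2\times F_2$ (see~\cite{Lev}). Rank three already suffices.

\begin{cor}
There is a group $E=\Z^3\rtimes F_k$ such that no algorithm decides, given a $k$-tuple $\mathbf s$ in $SL_3(\Z)$, whether
$\Z^3\rtimes_{\mathbf s}F_k\cong E$.
\end{cor}

\demo Let $\mathbf e$ consist of the six matrices $E_{ij}(1)$, and let $k=m+6$. Define $E$ by the tuple
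$(1,\dots,1,\mathbf e)$, and take $\mathbf s=(S_x,1,\dots,1)$. If $x$ halts, both tuples are Nielsen equivalent to
$(S_x,\mathbf e)$, so the two groups are isomorphic. In both groups, $\Z^3$ is the largest abelian normal subgroup. Hence,
an isomorphism between them makes their action groups $H_x$ and $SL_3(\Z)$ isomorphic, and this forces $x$ to halt. \qed

\begin{cor}
No single algorithm solves the conjugacy problem in all the groups $\Z^3\rtimes_{\mathbf s}F_m$.
\end{cor}

\demo Let $y\in\Lambda$ be a non-zero multiple of $y_0$. The elements $y$ and $-y$ are conjugate in
$\Lambda\rtimes_{S_x}F_m$ if and only if $-y\in H_xy$. This holds when $x$ halts. Otherwise it fails, by
Proposition~\ref{free}, since $\varphi_*(-y)=0$. \qed

\begin{cor}
For $n\geqslant3$, the finite index problem is unsolvable in $Aut(F_n)$ and in $Out(F_n)$.
\end{cor}

\demo Both groups map onto $GL_n(\Z)$ and, by a theorem of Magnus, the kernels are finitely generated. So, we can compute
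generators for the full preimage of a finitely generated subgroup of $SL_n(\Z)$. Now apply Theorem~\ref{main}. \qed

\section{Open problems}\label{open}

We end with three questions which our method does not answer.

\bigskip

\noindent{\bf Question 1.} Does $SL_3(\Z)$ contain a fixed finitely generated subgroup with unsolvable membership problem?

\medskip

\noindent{\it Commentary.} In our construction, one halting computation makes the subgroup equal to the whole group. A
fixed example would have to remain of infinite index in the presence of infinitely many halting computations. \qed

\medskip

\noindent{\bf Question 2.} Does Theorem~\ref{main} hold for $Sp_4(\Z)$?

\medskip

\noindent{\it Commentary.} Membership is unsolvable there, because this group contains $F_2\times F_2$. In
Proposition~\ref{free}, only the passage from $F^*$ to $F$ is degenerate, while the passage from $F$ to $F^*$ is the open
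condition~(\ref{back}). This asymmetry comes from the difference between vectors and covectors, which disappears for a
self-dual representation. \qed

\medskip

\noindent{\bf Question 3.} Is it decidable whether two given matrices generate $SL_3(\Z)$?

\medskip

\noindent{\it Commentary.} The number $m$ in Theorem~\ref{sl3} is very large, since every gadget contributes new
generators. \qed

\end{document}
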